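\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\FF}{\mathbb F}
\newcommand{\tV}{\widetilde V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\iv}{^{-1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Acylindrical hyperbolicity and finitely presented groups]{Acylindrical hyperbolicity is not a quasi-isometry invariant of finitely presented groups}
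\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct two finitely presented groups which are bi-Lipschitz equivalent, such that the first is acylindrically hyperbolic and every homogeneous quasimorphism on the second is a homomorphism. In particular the second group is not acylindrically hyperbolic. Thus no condition on divergence, Morse quasi-geodesics or asymptotic cones characterizes acylindrical hyperbolicity, even among finitely presented groups.

The quasi-isometry comes from two actions of Thompson's group $V$ on the integer-valued continuous functions on the Cantor set. To obtain finite presentations we prove a version of Higman's embedding theorem which respects both actions, and apply it to the vertex groups of a triangle of groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Acylindrical actions and Morse elements}

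Dru\c tu, Mozes and Sapir \cite{DMS} showed that an acylindrical action of a finitely generated group on a tree, or on a suitable hyperbolic graph, is visible in the Cayley graph. Loxodromic elements are Morse, all asymptotic cones have cut-points, and the divergence is not linear.

The natural setting for these results is now the class of \emph{acylindrically hyperbolic} groups, that is, groups with a non-elementary acylindrical action on a hyperbolic space \cite{Os1}. These are also the groups with a non-degenerate hyperbolically embedded subgroup \cite{DGO,Os1}. Sisto \cite{Si} proved that all finitely generated groups in this class have Morse elements. The converse fails for the Tarski monsters of \cite{OOS}.

\subsection{The quasi-isometry problem}

Does some finer geometric property of the Cayley graph detect the action? In other words, is acylindrical hyperbolicity a quasi-isometry invariant? This was asked in \cite{DGO} and is \cite[Question 2.20(a)]{Os2}.

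The corresponding statement holds for hyperbolic groups and, by a theorem of Dru\c tu \cite{Dr}, for relatively hyperbolic groups. Acylindrical hyperbolicity is detected by the geometry within the class of CAT(0) groups (see \cite{Ge}), and within the classes covered by the weak rank rigidity theorem of Dru\c tu, Spriano and Zbinden \cite{DSZ}. Goldsborough, Hagen, Petyt and Sisto \cite{GHPS} proved it for groups quasi-isometric to many hierarchically hyperbolic groups. Hughes and Mart\'\i nez-Pedroza \cite{HM} gave sufficient conditions in terms of quasi-isometries of pairs.

\subsection{The main results of the paper}

We show that the answer is negative already for finitely presented groups.

\begin{theorem}[See Proposition \ref{p:GH} and Theorems \ref{t:H}, \ref{t:G}]\label{t:main}
There exist finitely presented groups $G$ and $H$ such that:
\begin{enumerate}
\item there is a bi-Lipschitz bijection $G\to H$;
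\item $G$ is acylindrically hyperbolic;
\item every homogeneous quasimorphism $H\to\R$ is a homomorphism. In particular $H$ is not acylindrically hyperbolic.
\end{enumerate}
\end{theorem}

The bijection is the identity on a common normal subgroup, and this subgroup contains a Morse element of $G$. So the same element is Morse in $H$. The two groups have equivalent divergence functions and bi-Lipschitz equivalent asymptotic cones, all of which have cut-points.

The second result is the embedding theorem used in the proof. The group $\Gamma$ in its statement is defined in Section \ref{s:two}. It contains two copies $V$ and $\tV$ of Thompson's group. A $\Gamma$-group is \emph{effective} if it has a recursively enumerable $\Gamma$-invariant presentation of the kind described in Section \ref{s:gg}.

\begin{theorem}[See Theorem \ref{t:higman} and Lemma \ref{l:qi}]
Every effective $\Gamma$-group embeds equivariantly in a $\Gamma$-group $Q$ such that $Q\rtimes V$ and $Q\rtimes\tV$ are finitely presented and the natural bijection between them is bi-Lipschitz.
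\end{theorem}

\subsection{Outline of the construction}

We have $G=N\rtimes(\tV\times\Z)$ and $H=N\rtimes(V\times\Z)$ for one group $N$ with an action of $\Gamma\times\Z$. The generators of $N$ are indexed by data which include integer-valued functions on the Cantor set. A function is \emph{marked} if it vanishes at a base point. This notion is $\tV$-invariant, and certain generators with marked indices will be loxodromic for an action of $G$ on a quasi-tree.

From the point of view of $V$, marked functions are negligible. Each relevant function has a finite family of $V$-translates, very few of which are marked, and this remains true after applying any element of $\Gamma$. We use this to split every word into boundedly many factors, and to shorten suitable products of $V$-translates of each factor. These relations kill the quasimorphisms of $H$ and do no harm to $G$.

To make the presentation finite, we glue copies of a Cayley complex along simplices until there is one orbit of triangles, and we apply the embedding theorem to the vertex stabilizers. This creates new words, which have to be split and shortened in their turn. The factor $\Z$ repeats the process. We have no control of distortion in the embedding theorem, so we cannot compute which markers are relevant for a given word. Instead we subdivide the cells so that the \emph{number} of such markers is bounded in terms of the length of the word, and the presentation uses only this bound.

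The formula for the quasi-isometry goes back to Dioubina's wreath products \cite{Di}. The basic pair of actions is an instance of a quasi-isometrically trivial central extension, a phenomenon studied in \cite{FS,AM}. Section \ref{s:higman} follows Higman's method of benign subgroups \cite{Hi}, \cite[IV.7]{LS}.

\section{General preliminaries}

\subsection{Quasimorphisms and projections}

A \emph{homogeneous quasimorphism} of defect at most $\delta$ is a real function $f$ on a group such that $|f(gh)-f(g)-f(h)|\le\delta$ and $f(g^n)=nf(g)$ for all $g,h$ and $n\in\Z$. It is invariant under conjugation, additive on commuting elements, and bounded by $\delta$ on commutators. If it vanishes on a normal subgroup, it descends to the quotient. See \cite{Ca}. Every acylindrically hyperbolic group has a homogeneous quasimorphism which is not a homomorphism \cite{BF}, \cite[Theorem 1.2]{Os1}.

Let $\mathbf Y$ be a family of lines, that is, spaces isometric to $\R$. Suppose that a non-empty set $\pi_A(B)\subset A$ is given for all $A\ne B$ in $\mathbf Y$, and put $d_A(B,C)=\diam(\pi_A(B)\cup\pi_A(C))$. The axioms of Bestvina, Bromberg and Fujiwara \cite{BBF} require, for some constant $\theta$:
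\begin{itemize}
\item[(P0)] $\diam\pi_A(B)\le\theta$;
\item[(P1)] $\min\{d_A(B,C),d_B(A,C)\}\le\theta$ for distinct $A,B,C$;
\item[(P2)] for all $B,C$, only finitely many $A$ satisfy $d_A(B,C)>\theta$.
\end{itemize}

\begin{proposition}\label{p:bbf}
Let a group $G$, not virtually cyclic, act isometrically on the disjoint union of the lines in $\mathbf Y$, preserving projections which satisfy {\rm (P0)--(P2)}. Suppose that the stabilizer of some line $A$ is generated by a non-trivial translation $r$. Then $G$ is acylindrically hyperbolic. If $G$ is finitely generated, then $r$ is Morse.
\end{proposition}

\begin{proof}
By \cite[Theorems A and B]{BBF}, $G$ acts on a quasi-tree in which the lines embed isometrically and equivariantly, and distinct lines have uniformly bounded nearest point projections to each other. So $r$ is loxodromic. Fix $x\in A$ and $\epsilon>0$. For large $n$, an element moving both $x$ and $r^nx$ by at most $\epsilon$ must preserve $A$. There are finitely many such elements in $\la r\ra$, so $r$ is a WPD element. Now apply \cite[Theorems 1.2 and 1.4]{Os1} and \cite{Si}.
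\end{proof}

\subsection{Two actions of Thompson's group}\label{s:two}

Let $\cK$ be the Cantor set and $V$ Thompson's group of homeomorphisms of $\cK$ \cite{CFP}. The group $V$ is finitely presented. It is transitive on proper non-empty clopen sets, with stabilizers isomorphic to $V\times V$, and it has finitely many orbits on pairs of clopen sets. It is uniformly simple \cite{GG} and contains an involution, so its homogeneous quasimorphisms vanish.

Let $P=C(\cK,\Z)$ and let $\zeta\in P$ be the constant function $1$. Let $M$ be the group of automorphisms
\[
p\mapsto p+\mu(p)\zeta,\qquad \mu\in\Hom(P,\Z),\quad\mu(\zeta)=0,
\]
and put $\Gamma=M\rtimes V\le\operatorname{Aut}(P)$. Fix $\xi\in\cK$. The elements of $\Gamma$ which preserve evaluation at $\xi$ form a second complement $\tV$ to $M$. Its element lying over $v\in V$ is
\[
\tilde v(p)=vp+\big(p(\xi)-(vp)(\xi)\big)\zeta .
\]

A \emph{marker} is a function $1_U-c\zeta$, where $c\in\Z$ and $U$ is a proper non-empty clopen set. The set $\Pi$ of markers is $\Gamma$-invariant. A marker is \emph{marked} if it vanishes at $\xi$. This property is $\tV$-invariant.

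A \emph{$\Gamma$-group} is a group with an action of $\Gamma$ by automorphisms. An \emph{image of $P$} in it is the image of an equivariant homomorphism.

\begin{lemma}\label{l:qi}
Let $\Gamma\times\la t\ra$ act on a group $N$, where $\la t\ra$ is cyclic. Suppose that $N$ is generated by the $\Gamma\times\la t\ra$-translates of finitely many images of $P$ and finitely many elements fixed by $M$. Then $N\rtimes(\tV\times\la t\ra)$ and $N\rtimes(V\times\la t\ra)$ are finitely generated, and $x\tilde vt^k\mapsto xvt^k$, $x\in N$, is a bi-Lipschitz bijection between them.
\end{lemma}

\begin{proof}
Fix a proper non-empty clopen set $U$. Let $S$ consist of the given $M$-fixed elements and of $\varphi(1_U)$, $\varphi(\zeta)$ for each given homomorphism $\varphi\colon P\to N$. Each group is generated by $S$ and generators of the acting group. The bijection respects right multiplication by the latter generators.

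For $s\in S$ we have $\tilde v(s)=v(s)$, unless $s=\varphi(1_U)$. In that case $\tilde v(s)=v(s)\varphi(\zeta)^\epsilon$ with $\epsilon\in\{0,\pm1\}$. Since $\zeta$ is fixed by $\Gamma$, right multiplication by $s$ in either group corresponds to right multiplication by a word of length at most $2$ in the other.
\end{proof}

\subsection{Test families}

\begin{lemma}\label{l:test}
For every rational $\epsilon>0$ one can compute a finite family $(U_e)_{e\in E}$ of proper non-empty clopen sets, with $|E|\ge1/\epsilon$, such that
\[
|\{e\in E:\psi(1_{U_e})=c\}|\le\epsilon|E|
\]
for every $\psi\in\Hom(P,\Z)$ and every integer $c\neq0$.
\end{lemma}

\begin{proof}
Take $J=\lceil12/\epsilon\rceil$ and $m=2^J$. Partition $\cK$ into non-empty clopen sets $C_0,\dots,C_m$. For $1\le j\le J$ and $\omega\in\{0,1\}^{J\times m}$, let $U_{j,\omega}$ be the union of those $C_k$, $k\ge1$, for which $\omega_{1k}=\dots=\omega_{jk}=1$. Let $E$ be the set of pairs $(j,\omega)$ with $U_{j,\omega}\neq\emptyset$. Since $(1-2^{-J})^m<1/2$, at least half of all pairs lie in $E$. In particular $|E|\ge1/\epsilon$.

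Choose $\omega$ uniformly at random. Let $n$ be the number of $k\ge1$ with $\psi(1_{C_k})\ne0$; we may assume $n>0$. Let $\nu_j$ be the number of such $k$ with $\omega_{ik}=1$ for all $i<j$. This is a binomial variable with mean $a_j=2^{1-j}n$.

Condition on the first $j-1$ rows of $\omega$. The probability that $\psi(1_{U_{j,\omega}})=c$ is $0$ if $\nu_j=0$. By the Erd\H os--Littlewood--Offord inequality \cite{Er}, it is always at most $\binom{\nu_j}{\lfloor\nu_j/2\rfloor}2^{-\nu_j}\le(\nu_j+1)^{-1/2}$. Since $\mathbb E\,(\nu_j+1)\iv\le1/a_j$, the unconditional probability is at most $\min\{a_j,a_j^{-1/2}\}$. The sum of these numbers over $j$ is less than $6$. So the proportion of $e\in E$ with $\psi(1_{U_e})=c$ is at most $12/J$.
\end{proof}

\section{An equivariant Higman embedding theorem}\label{s:higman}

\subsection{Finitely presented and effective $\Gamma$-groups}\label{s:gg}

In this section all subgroups and subsets are $\Gamma$-invariant, all homomorphisms are equivariant, and all stable letters are fixed by $\Gamma$.

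\begin{definition}
A $\Gamma$-group $F$ is \emph{$\Gamma$-f.g.} if it is generated by finitely many images of $P$ together with an invariant subgroup which is finitely generated and fixed pointwise by $M$. It is \emph{$\Gamma$-f.p.} if in addition $F\rtimes V$ is finitely presented.
\end{definition}

Amalgams and HNN extensions of $\Gamma$-f.p.\ groups over $\Gamma$-f.g.\ subgroups are $\Gamma$-f.p. So are direct products. Indeed, finitely many $V$-orbits of relations make two images of $P$ commute, because $V$ has finitely many orbits on pairs of clopen sets. An invariant finitely generated subgroup commutes with $\varphi(P)$ as soon as its generators commute with $\varphi(1_U)$ for one proper non-empty $U$.

A finitely presented group containing $V$ is a $\Gamma$-f.p.\ group, on which $\Gamma$ acts through conjugation by $V$.

Let $\cC=\N\times V^{<\infty}\times P^{<\infty}$, where the superscript denotes finite sequences. The group $\Gamma$ acts trivially on $\N$ and acts on $V$ by left multiplication through $\Gamma\to V$. An \emph{effective $\Gamma$-set} is an invariant recursively enumerable (r.e.) subset of $\cC$. Finite sequences of elements of $\cC$ can be encoded in $\cC$ computably and equivariantly. Note that the union of the $\Gamma$-orbits of an r.e.\ set is r.e., since the action of an element of $M$ on a finite tuple is determined by finitely many integers.

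A $\Gamma$-group is \emph{effective} if it has a presentation with an effective $\Gamma$-set of generators and an invariant r.e.\ set of relators.

\begin{theorem}\label{t:higman}
Every effective $\Gamma$-group $S$ embeds in a $\Gamma$-f.p.\ group $Q$. Moreover $Q$ can be chosen so that every element of $S$ is a commutator in $Q$, and $Q$ is generated by one image of $P$ and two elements fixed by $M$.
\end{theorem}

\subsection{Benign subgroups and benign sets}

Let $F$ be $\Gamma$-f.p. A subgroup $K\le F$ is \emph{benign} if $K=F\cap K'$ for a $\Gamma$-f.g.\ subgroup $K'$ of a $\Gamma$-f.p.\ group $F'\ge F$. By amalgamating over $F$ we see that $K$ is then benign in every $\Gamma$-f.p.\ group containing $F$, and that one $F'$ can serve for two benign subgroups.

\begin{lemma}\label{l:benign}
The intersection and the join of two benign subgroups are benign. If $\varphi\colon F\to F_1$ is a homomorphism of $\Gamma$-f.p.\ groups, then $\ker\varphi$ is benign, and so is the image of every benign subgroup.
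\end{lemma}

\begin{proof}
Let $K_i=F\cap K_i'$, $i=1,2$. Adjoin to $F'$ stable letters $t_i$ centralizing $K_i'$. Britton's lemma gives
\[
K_1\cap K_2=F\cap t_2t_1Ft_1\iv t_2\iv,\qquad \la K_1,K_2\ra=F\cap\la t_1Ft_1\iv,t_2Ft_2\iv\ra .
\]
The graph $\Delta\le F\times F_1$ of $\varphi$ is $\Gamma$-f.g. We have $\ker\varphi=F\cap\Delta$ and $\varphi(K)=F_1\cap\la F,\Delta\cap\la K,F_1\ra\ra$.
\end{proof}

In $F*\la z\ra$, with $z$ fixed by $\Gamma$, write $z_x=xzx\iv$ for $x\in F$. These elements freely generate the kernel of the retraction to $F$. Call $X\subset F$ a \emph{benign set} if $\la z_x:x\in X\ra$ is a benign subgroup of $F*\la z\ra$.

\begin{lemma}\label{l:sets}
\begin{enumerate}
\item Every set defined from benign sets by conjunctions, existential quantifiers, homomorphisms and group operations is benign.
\item A benign set generates a benign subgroup.
\item If $M$ acts trivially on $F$, then every r.e.\ subset $X\subset F$ is benign.
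\end{enumerate}
\end{lemma}

\begin{proof}
(1) Intersections and homomorphic images of benign sets are benign by Lemma \ref{l:benign}, and $\{1\}$ is benign. If $X$ is benign and $K$ is a $\Gamma$-f.g.\ subgroup, then $KX$ is benign, because $\la z_y:y\in KX\ra$ is the intersection of $\la K,z_x:x\in X\ra$ with the kernel of the retraction. Hence the sets $X\times F_1$ and the graphs of homomorphisms are benign. So is the graph of multiplication $\{(x,xy,y)\}$, which is the product of the subgroups $\{(x,x,1)\}$ and $\{(1,y,y)\}$. This gives (1).

(2) Consider the HNN extension of $F\times F$ with $z\iv(1,x)z=(x,x)$. The first factor $F$ and $z$ generate a free product, and $(1,x)z(1,x)\iv=z(x,1)$. So $\la z(x,1):x\in X\ra$ is benign, being an image of $\la z_x:x\in X\ra$. Take its join with $\la z\ra$ and intersect with the first factor.

(3) Let $F_1=F*\la z\ra$, and let $F_2$ be its HNN extension in which $t$ centralizes $K=\la z_x:x\in X\ra$. The group $F_2\rtimes V$ is finitely generated and recursively presented. By Higman's theorem \cite{Hi} it embeds in a finitely presented group. This group contains $V$, so it is a $\Gamma$-f.p.\ group containing $F_2$. Finally $K=F_1\cap tF_1t\iv$.
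\end{proof}

By (3), applied to $\Z$, and (1), elements fixed by $\Gamma$ may be used as constants in (1).

\subsection{A group of codes}

Let $T$ be Houghton's group on three rays. It is finitely presented \cite{Br} and acts highly transitively on a countable set $\Omega=\{1,2,\dots\}$. The pointwise stabilizers of finite sets are isomorphic to $T$. Using parentheses in exponents for finite support, put
\[
D_0=\big((P^{(\Omega)}\oplus P^{(\Omega)})\rtimes\Z^{(\Omega\times\Omega)}\big)\rtimes T ,
\]
where a matrix $\lambda$ acts by $(a,b)\mapsto(a,b+\lambda a)$, and $\Gamma$ acts on the copies of $P$. We identify $P^{(\Omega)}$ with the second summand, so that $[\lambda,(a,b)]=\lambda a$.

The kernel of $D_0\to T$ is generated by the matrix units and by the functions $1_U$ placed in single coordinates. Its relations are additivity in $U$ and the commutation relations between pairs of generators. The group $V\times T$ has finitely many orbits of generators and relations, and the generators have finitely generated stabilizers. As in \cite{Co}, it follows that $D_0\rtimes V$ is finitely presented. So $D_0$ is $\Gamma$-f.p. The same holds for $\Z^{(\Omega\times\Omega)}\rtimes T$, and for the quotient $\bar D_0$ obtained by replacing $P$ with $P/\Z\zeta$. On the last two groups $M$ acts trivially.

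Let $W=\Z\times(V*\la y\ra)$, with $V$ acting by conjugation, and let $D=W\times D_0$. We embed $\cC$ in $W\times P^{(\Omega)}\subset D$, computably and equivariantly. The sequence $(v_i)$ is recorded by $\prod v_iyv_i\iv$, and the sequence of functions by a vector. The length of the latter sequence and the integer are recorded in the factor $\Z$.

\begin{lemma}\label{l:codes}
Every invariant r.e.\ subset $X$ of $(W\times P^{(\Omega)})^3$ is benign in $D^3$.
\end{lemma}

\begin{proof}
Let $\bar X$ be the set of tuples $(w_1,w_2,w_3,\lambda_0,\dots,\lambda_3,\bar g)$, with $\bar g\in\bar D_0$, for which there is a partition $U_1,\dots,U_d$ of $\cK$ into non-empty clopen sets with the following properties. Put $a^0=(1_{U_1},\dots,1_{U_d},0,\dots)$. We require that:
\begin{itemize}
\item $\bar g$ is the image of $(a^0,0)$;
\item $\lambda_0a=(a_1+\dots+a_d,0,\dots)$ for all $a$;
\item the matrices $\lambda_j$ vanish outside the first $d$ columns;
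\item $(w_j,\lambda_ja^0)_{j=1,2,3}\in X$.
\end{itemize}
The set $\bar X$ is invariant and r.e., so it is benign by Lemma \ref{l:sets}(3). We claim that
\[
X=\{(w_j,[\lambda_j,g])_{j=1,2,3}:\ g\in D_0,\ [\lambda_0,g]=(\zeta,0,\dots),\ (w,\lambda,\bar g)\in\bar X\}.
\]
Every element of $X$ has this form, since finitely many continuous functions are constant on the parts of one partition. Conversely, let $g=(a,b)$ satisfy the conditions. Then $a_i=1_{U_i}+m_i\zeta$ for $i\le d$, with $\sum_{i\le d} m_i=0$. So an element of $M$ maps $1_{U_i}$ to $a_i$ for all $i\le d$, and the tuple lies in $X$ by invariance. Lemma \ref{l:sets}(1) completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t:higman}}

Taking all words as new generators, we may assume that $S$ has a generating set $X\subset\cC\subset D$ and an invariant r.e.\ set of relators $x_1x_2x_3$. Write $\bar x\in S$ for the generator $x$. Form the HNN extension $S_1$ of $S*D*\la z\ra$ with $tz_xt\iv=\bar xz_x$ for $x\in X$. Eliminating the $\bar x$ gives $S_1=F/R$. Here $F=D*\la z\ra*\la t\ra$, and $R$ is generated by the conjugates of the words $[t,z_{x_1}][t,z_{x_2}][t,z_{x_3}]$. By Lemmas \ref{l:codes} and \ref{l:sets}, $R$ is benign.

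We now use Higman's rope trick. Write $R=F\cap R'$ in $F'$, and let $F''$ be the HNN extension of $F'$ in which $u$ centralizes $R'$. Then $\la F,uFu\iv\ra$ is the double of $F$ along $R$. It has a homomorphism $\varphi$ to $S_1$ which is the quotient map on $F$ and is trivial on $uFu\iv$. Let $S_2$ be the HNN extension of $F''\times S_1$ which conjugates $(x,1)$ to $(x,\varphi(x))$ for $x$ in the double.

The relations $R$ of the second factor follow from the relations of $F''\times F$ and the conjugation relations on $F$ and $uFu\iv$. Indeed, for $x\in R$ the element $(x,1)=(uxu\iv,1)$ is conjugated both to $(x,x)$ and to $(x,1)$. So $S_2$ is $\Gamma$-f.p., and it contains $S$.

In the HNN extension $S_3$ of $S_2\times S_2$ which conjugates $(x,1)$ to $(x,x)$, every element of $1\times S_2$ is a commutator. Suppose that $S_3$ is generated by images $\varphi_i(P)$ and an $M$-fixed finitely generated subgroup $W_0$. Adjoin to $S_3\times P$ stable letters $t_i$ conjugating $P$ to the graph of $\varphi_i$. The resulting group $S_4$ is generated by $P$ and $W_1=\la W_0,t_i\ra$. Since $W_1\rtimes V$ lies in a finitely presented group, it embeds in a two-generated finitely presented group $W_2$. Take $Q=S_4*_{W_1}W_2$. \qed

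\section{Construction of the groups}\label{s:constr}

We write $F(X)$ for the free group on a set $X$.

\subsection{An infinite presentation}\label{s:pres}

We define numbers $s(n)$ and families $(U_e)_{e\in E_\ell}$ by simultaneous recursion. Let $E_\ell$, with a fixed order, be given by Lemma \ref{l:test} for
\begin{equation}\label{e:eps}
\epsilon=\frac1{\ell(\ell+1)\,s(\ell+1)} .
\end{equation}
Put $s(n)=1$ for $n\le8$, and
\begin{equation}\label{e:s}
s(n)=8n^4\,s(n-1)\max_{1\le\ell\le n/8}|E_\ell|\qquad(n\ge9).
\end{equation}

Let $\FF_0=P*P*P*F(V\times\{1,\dots,6\})$. The set $\cA$ of \emph{letters} consists of the non-zero elements of the three copies of $P$, the free generators, and their formal inverses. Let $\cR=V\times\Pi$. The \emph{marker} of $r\in\cR$, and of its formal inverse, is its second coordinate.

We start with a presentation of $\FF_0*F(\cR)$. Its generators are $\cA$, $\cR$ and the formal inverses of $\cR$. Its relators are the products of a generator with its inverse, and the products $p_1p_2p_3$ of letters from one copy of $P$ with sum zero.

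To \emph{attach an $m$-grid along a word $W$} of length $n$, tile the rectangle $[0,n]\times[0,m]$ by unit squares. Label the top side by $W$, the left and bottom sides by empty words, and all other unit edges by new generators. Add the boundary words of the squares as relators.

Let $x_{ij}$ be the element read along any path from $(0,0)$ to $(i,j)$, and let $W[i]$ be the prefix of $W$ of length $i$. Then $x_{im}=W[i]$ and $x_{0j}=x_{i0}=1$. The new group is the free product of the old one and the free group on the remaining $x_{ij}$. The right side of the grid is a word of length $m$ which is equal to $W$.

A \emph{standard frame} is a tuple $p=(1_{U_1},\dots,1_{U_d})$, where $d\ge2$ and the $U_i$ are non-empty clopen sets partitioning $\cK$. A \emph{frame} is a $\Gamma$-translate of a standard frame. The symbol $I$ will denote a proper non-empty subset of $\{1,\dots,d\}$, and $p_I=\sum_{i\in I}p_i$. We order these subsets lexicographically. We attach two kinds of grids.

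\medskip
\noindent\textbf{Splittings.} A \emph{splitting of size $\ell\ge1$} is a pair $\kappa=(w,p)$. Here $p$ is a frame, and $w$ is a word of length $\ell$ in $\cA$ whose letters from the copies of $P$ are integer combinations of the $p_i$. For each $\kappa$ attach a $(2^d-2)\ell$-grid along $w$. Cut its right side into consecutive words $u_I(\kappa)$ of length $\ell$, so that
\begin{equation}\label{e:split}
w=\prod_Iu_I(\kappa).
\end{equation}

\noindent\textbf{Tests.} Take a splitting $\kappa=(w,p)$ of size $\ell$ with standard frame, a subset $I$, and elements $v_e\in V$ with $v_ep_I=1_{U_e}$ for $e\in E_\ell$. A \emph{test of size $\ell$} is a tuple $(I,(\kappa_e)_{e\in E_\ell})$ of the form $\kappa_e=\gamma v_e\kappa$, where $\gamma\in\Gamma$. For each test attach an $m_\ell$-grid along
\[
\prod_{e\in E_\ell}u_I(\kappa_e),\qquad\text{where } m_\ell=\lfloor|E_\ell|/\ell\rfloor+1\le2|E_\ell|/\ell .
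\]

The result is a $\Gamma$-invariant presentation of $\FF=\FF_0*F(\cR)*F(\cX)$, where $\cX$ is the set of the free generators $x_{ij}$ of all grids. The generators and the relators form effective $\Gamma$-sets. Every relator has length at most $4$, and every generator occurs in a relator.

The \emph{weight} $\lambda$ of a generator is $100\ell$ if it is a new generator of a grid of size $\ell$, and $100$ otherwise.

\subsection{The subdivision}

Let $\bar\FF_0$ be any quotient $\Gamma$-group of $\FF_0$, and put
\[
L=\bar\FF_0*F(\cR)*F(\cX).
\]
Let $X$ be the cover of the presentation complex with vertex set $L$. It is simply connected if $L=\FF$.

Subdivide each edge $a$ of $X$ into $4\lambda(a)$ unit segments. Regard each $2$-cell as a cylinder over its boundary, with height equal to its circumference, closed at the top by one polygon. Tile the cylinder by unit squares. Let $Y$ be the barycentric subdivision of the result. The vertices of $Y$ have three types, each triangle has one vertex of each type, and every cell lies in a triangle. The group $L$ acts freely on $Y$.

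To each vertex $y$ of $Y$ we assign a subgraph $\rho(y)$ of $X$. If $y$ is the center of a top polygon, $\rho(y)$ is the boundary of the corresponding $2$-cell. Any other $y$ lies over a point of an edge $a$ of $X$. Then $\rho(y)$ is $a$ if this point is the midpoint of $a$, and the nearer endpoint of $a$ otherwise.

For a subcomplex $Y'\subset Y$, let $\rho(Y')$ be the union of the $\rho(y)$ over its vertices. If $y,y'$ are adjacent, one of $\rho(y),\rho(y')$ contains the other. So $\rho$ preserves connectedness. Call a subgraph of $X$ \emph{small} if it lies in the boundary of one $2$-cell.

\begin{lemma}\label{l:subdiv}
Let $Y'$ be a connected union of $n$ closed cells of $Y$. Then either $\rho(Y')$ is small, or the total weight of its edges is at most $12n$. In particular $\rho(Y')$ is small if $n\le8$.
\end{lemma}

\begin{proof}
Let $a$ be an edge of $\rho(y)$, where $y\in Y'$. Let $B$ be the ball of radius $\lambda(a)$ about $y$ in the $1$-skeleton of $Y$. If $y$ has height greater than $2\lambda(a)$, then $B$ lies in the interior of one $2$-cell of $X$ containing $a$. Otherwise $B$ lies over the interior of $a$ and misses all top polygons, so $\rho(B)=a$. In both cases $\rho(B)$ is small and $B$ lies in the open star of $a$, that is, in the union of the open cells whose closures contain $a$.

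If $\rho(Y')$ is not small, then $Y'$ leaves $B$. Being connected, it has at least $\lambda(a)$ vertices in the open star of $a$. There are at most $3n$ vertices in $Y'$, and each of them lies in at most four open stars of edges.
\end{proof}

\subsection{Three gluings}\label{s:glue}

Let $\cT$ be the set of triangles of $Y$ lying in the $2$-cells of $X$ based at $1$. It is a $\Gamma$-invariant set of representatives for the $L$-orbits of triangles. As an abstract $\Gamma$-set it is effective and independent of $L$.

Choose $\tau_0\in\cT$ containing the vertex $1$, in a cell with relator $\zeta\cdot(-\zeta)$. Then $\Gamma$ fixes $\tau_0$, and $\rho(\tau_0)=\{1\}$. For a face $\sigma$ of $\tau_0$, let $\sigma(\tau)$ be the face of $\tau$ of the same type.

We build groups $L\le L_1\le L_2\le L_3$ and complexes $Y\subset Y_1\subset Y_2\subset Y_3$. At each step the new complex is a tree of copies of the previous one, glued along closed cells according to the Bass--Serre tree. Everything is $\Gamma$-equivariant.

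\medskip
\noindent\textbf{Step 1: triangles.} Let $L_1=L*F(d_\tau:\tau\in\cT\setminus\{\tau_0\})$ and $d_{\tau_0}=1$. Take a copy $gY$ for each coset $gL$, and glue $g\tau$ to $gd_\tau\tau_0$, preserving types. The group $L_1$ acts simply transitively on the triangles of the resulting complex $Y_1$.

The stabilizer $S_\sigma$ of a face $\sigma$ of $\tau_0$ acts freely on the subtree of copies containing $\sigma$. The quotient graph has a vertex for each $L$-orbit of cells of the type of $\sigma$. It has one edge for each $\tau\ne\tau_0$, joining the orbits of $\sigma(\tau)$ and $\sigma$. Hence killing $L$ maps $S_\sigma$ isomorphically onto
\[
\la d_\tau\iv d_{\tau'}:\ \sigma(\tau)\in L\sigma(\tau')\ra\le F(d_\tau).
\]
So the groups $S_\sigma$ and the inclusions between them are effective and do not depend on $L$.

\medskip
\noindent\textbf{Step 2: edges.} The map $d_\tau\mapsto z_\tau$ embeds $F(d_\tau)$ in the $\Gamma$-f.p.\ group $D*\la z\ra$. For each of the three edges $\sigma$ of $\tau_0$, amalgamate $L_1$ along $S_\sigma$ with a copy $K_\sigma$ of $D*\la z\ra$. This gives $L_2$. The complex $Y_2$ is obtained from copies of $Y_1$ by gluing $g\sigma$ to $gk\sigma$ for $k\in K_\sigma$.

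Let $o$ be the common vertex of the edges $\sigma,\sigma'$ of $\tau_0$. The action on the subtree of spaces containing $o$ shows that its stabilizer is now
\[
S'_o=K_\sigma*_{S_\sigma}S_o*_{S_{\sigma'}}K_{\sigma'} .
\]
This $\Gamma$-group is effective and independent of $L$.

\medskip
\noindent\textbf{Step 3: vertices.} Fix, once and for all, embeddings $S'_o\le Q_o$ given by Theorem \ref{t:higman}. Amalgamate $L_2$ with the three groups $Q_o$ along the $S'_o$, and glue copies of $Y_2$ along vertices accordingly. This gives $L_3$ and $Y_3$.

\medskip

We write $L^+=L_3$. This group acts simply transitively on the triangles of $Y_3$. The edges of $\tau_0$ have stabilizers $K_\sigma$, and its vertices have stabilizers $Q_o$. Since the groups attached in the three steps do not depend on $L$,
\begin{equation}\label{e:push}
L^+=\FF^+/\la\!\la\ker(\FF_0\to\bar\FF_0)\ra\!\ra .
\end{equation}

For $L=\FF$ the complex $Y_3$ is simply connected, and $\tau_0$ is a strict fundamental domain. So $\FF^+$ is the free product of the three groups $Q_o$ with the subgroups $K_\sigma$ identified \cite[II.12.21]{BH}. In particular $\FF^+$ is $\Gamma$-f.p. By the last assertion of Theorem \ref{t:higman}, there is an equivariant surjection
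\[
\eta\colon\FF_0\to\FF^+
\]
which maps every letter into one of the groups $Q_o$. We also have the inclusion $\iota\colon\FF_0\to\FF^+$.

\subsection{The groups $G$ and $H$}

Take copies $\FF^+_j$ of $\FF^+$, $j\in\Z$, with the corresponding maps $\eta_j,\iota_j$. Let $N$ be their free product modulo the relations
\[
\eta_{j-1}(x)=\iota_j(x)\qquad(x\in\FF_0).
\]
Define $N_k$ in the same way, using only $j\le k$. Then $N_k$ is a quotient of $\FF_0$ by means of $\eta_k$. By \eqref{e:push},
\[
N_k=L(k)^+,\qquad\text{where } L(k)=N_{k-1}*F(\cR)*F(\cX).
\]
So $N_{k-1}$ embeds in $N_k$, and $N=\bigcup_kN_k$. The shift $t$ of the index $j$ is an automorphism of $N$ commuting with $\Gamma$. Put
\[
G=N\rtimes(\tV\times\la t\ra),\qquad H=N\rtimes(V\times\la t\ra).
\]

\begin{proposition}\label{p:GH}
The groups $G$ and $H$ are finitely presented, and there is a bi-Lipschitz bijection $G\to H$ which is the identity on $N$.
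\end{proposition}

\begin{proof}
The bijection is given by Lemma \ref{l:qi}. The group $H$ is obtained from the finitely presented group $\FF^+\rtimes V$ by adding a generator $t$ and the relations $[t,v]=1$ and $t\iv\eta(x)t=\iota(x)$. Since $V$ and $\FF_0\rtimes V$ are finitely generated, finitely many of these relations suffice. Finite presentability is a quasi-isometry invariant \cite[I.8.24]{BH}, so $G$ is finitely presented too.
\end{proof}

\section{Quasimorphisms on $H$}

\begin{theorem}\label{t:H}
Every homogeneous quasimorphism on $H$ is a homomorphism.
\end{theorem}

\begin{proof}
Let $f$ be a homogeneous quasimorphism of defect $\delta$. We work in $L(0)\le N_0$. Elements of the groups $S_o$ are commutators, so $|f|\le\delta$ on them.

Let $\kappa=(w,p)$ be a splitting of size $\ell$ with standard frame, and fix $I$. Since $V$ is transitive on proper non-empty clopen sets, there is a test $(I,(v_e\kappa))$. Put $W=\prod_eu_I(v_e\kappa)$. The factors are conjugate to $u_I(\kappa)$ in $H$, so
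\[
\big|f(W)-|E_\ell|f(u_I(\kappa))\big|\le\delta|E_\ell| .
\]

The right side of the test grid joins the vertices $1$ and $W$ by a path of $800\ell m_\ell\le1600|E_\ell|$ edges of $Y$. Choose a triangle containing each of these edges. We get a sequence of triangles from $\tau_0$ to $W\tau_0$ in which consecutive terms share a vertex. Hence $W$ is a product of at most $1600|E_\ell|+1$ elements of the groups $S_o$. It follows that $|f(W)|\le3202\,\delta|E_\ell|$, and so
\[
|f(u_I(\kappa))|\le3203\,\delta .
\]

Now let $g\in N$. After conjugation by a power of $t$ it lies in $N_{-1}$, and is represented by a non-empty word $w$ in $\cA$. Choose a standard frame $p$, with $d$ parts, such that $(w,p)$ is a splitting. Then $(w^n,p)$ is a splitting for every $n\ge1$. By \eqref{e:split}, $n|f(g)|\le3204\cdot2^d\delta$ for all $n$, so $f(g)=0$.

Thus $f$ descends to $V\times\Z$. It vanishes on $V$, so it is a homomorphism.
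\end{proof}

\section{The group $G$ is acylindrically hyperbolic}

Fix $k$. In this section $L=L(k)$, and $X,Y,Y_1,Y_2,Y_3$ are the corresponding complexes. We identify $g\in N_k$ with the triangle $g\tau_0$ of $Y_3$. A finite subset of $N_k$ is \emph{connected} if the union of its triangles is connected. Every letter fixes a vertex of $\tau_0$, so the set of prefixes of a word in $\cA$ is connected.

\subsection{Gates}

Consider one of the three trees of spaces in Section \ref{s:glue}, and a copy $Y'$ of the previous complex in it. The spaces containing a given cell $\sigma$ form a subtree. The \emph{gate} of $\sigma$ in $Y'$ is $\sigma$ itself if $\sigma\subset Y'$. Otherwise it is the gluing cell of the first edge on the geodesic from $Y'$ to this subtree.

Gates preserve inclusions of cells, so they take a family with connected union to a family with connected union. If $\sigma$ lies in a space $Y''\ne Y'$, then its gate is contained in the gluing cell of $Y'$ in the direction of $Y''$.

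Composing the three steps, we define the gate of a cell of $Y_3$ in any copy $gY$ of $Y$. For a connected set $Z\subset N_k$, apply $\rho$ to the union of the gates of its elements. We obtain a connected subgraph $Z(gY)$ of $gX$. Call the copy $gY$ \emph{active} for $Z$ if this subgraph is not small.

\begin{lemma}\label{l:active}
A connected set $Z$ of $n$ elements has at most $8n^3$ active copies. For each of them, the total weight of $Z(gY)$ is at most $12n$.
\end{lemma}

\begin{proof}
The second assertion is Lemma \ref{l:subdiv}. For the first, consider a connected union of $n$ cells in one of the trees of spaces. Choose a space containing each cell. The convex hull of the chosen vertices of the tree has at most $2n$ vertices which are chosen or branching. In every other copy all the gates lie in one gluing cell, or in two gluing cells which intersect.

Applying this three times, we see that in all but $(2n)^3$ copies of $Y$ the gates lie in a connected union of at most two cells. Such a copy is not active, by Lemma \ref{l:subdiv}.
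\end{proof}

\subsection{Cuts and base paths}

A \emph{system of cuts} assigns integers $0=b_0\le b_1\le\dots\le b_m=n$ to each $m$-grid attached along a word $W$ of length $n$. Given such a system, replace each free generator $x_{ij}\in\cX$ by
\[
c_{ij}=W[\min(i,b_j)]\iv x_{ij},
\]
first for splittings and then for tests. This gives a new decomposition $L=N_{k-1}*F(\cR)*F(c_{ij})$.

A \emph{factor coset} is a left coset in $L$ of $N_{k-1}$ or of $\la r\ra$, $r\in\cR$. For a factor coset $\Lambda$, let $\beta_\Lambda\colon L\to\Lambda$ be the retraction given by the first syllable of the normal form, transported by left translation. It is constant on every other factor coset and on every left coset of $F(c_{ij})$. Therefore
\begin{equation}\label{e:beta}
\beta_\Lambda(gx_{ij})=\beta_\Lambda\big(gW[\min(i,b_j)]\big)
\end{equation}
for all $g\in L$ and all vertices $(i,j)$ of a grid, including those on its boundary.

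We assign \emph{base paths} to the edges of $X$. They do not depend on the cuts.
\begin{itemize}
\item An edge labeled by $\cA$ or $\cR^{\pm1}$ is its own base path.
\item A new edge of a splitting grid belongs to a unique lift of this grid to $X$. Its base path is the top side of the lift.
\item A new edge of a test grid belongs to a unique lift of this grid. The top side of the lift consists of $|E_\ell|$ paths $u_I(\kappa_e)$, each lying in a lift of a splitting grid. The base paths are the top sides of these lifts.
\end{itemize}
Every base path of an edge $a$ has length $\lambda(a)/100$. It \emph{belongs} to a factor coset: a coset of $N_{k-1}$ if it is labeled by letters, and a coset of $\la r\ra$ if it is labeled by $r^{\pm1}$.

The base paths of one edge belong to distinct cosets. To see this for tests, consider the homomorphism $L\to\Z$ which sends the free generator $x_{ij}$ of each splitting grid to $j$, and kills $N_{k-1}$ and the other free generators. It takes the same non-zero value on all the words $u_I(\kappa_e)$ of a test. So its values on the cosets of the base paths form a non-constant arithmetic progression.

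\begin{lemma}\label{l:base}
Let $X'$ be a finite connected subgraph of $X$ and $\Lambda$ a factor coset. Let $X'_\Lambda$ be the union of those base paths of edges of $X'$ which belong to $\Lambda$. For every system of cuts the following holds. If $X'_\Lambda$ is empty, then $\beta_\Lambda$ is constant on the vertices of $X'$. Otherwise $X'_\Lambda$ is connected and contains their images.
\end{lemma}

\begin{proof}
By \eqref{e:beta}, $\beta_\Lambda$ maps a lifted splitting grid into its base path if this path belongs to $\Lambda$, and to a point otherwise. Again by \eqref{e:beta}, a lifted test grid has the same image as its top side. The top side is a concatenation of paths in splitting grids, and $\beta_\Lambda$ is constant on all of them except possibly the one whose base path belongs to $\Lambda$.

So the two ends of any edge are mapped into its base path belonging to $\Lambda$ if there is one, and to the same point otherwise. The lemma follows since $X'$ is connected.
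\end{proof}

\subsection{Supports}

We define the \emph{support} $\Sigma(Z)\subset\Pi$ of a connected set $Z\subset N_k$ by induction on $n=|Z|$, for all $k$ at once. Each active copy, with graph $X'=Z(gY)$, contributes:
\begin{itemize}
\item the markers of the edges of $X'$ labeled by $\cR^{\pm1}$;
\item the supports of the vertex sets of the non-empty graphs $X'_\Lambda$, where $\Lambda$ is a coset of $N_{k-1}$. These sets are first translated into $N_{k-1}$.
\end{itemize}
There are no active copies if $n\le8$, and then $\Sigma(Z)=\emptyset$. If $n\ge9$, the vertex set of $X'_\Lambda$ is connected and has at most $12n/100+1<n$ elements. So the definition makes sense. The support does not depend on any cuts, is invariant under left translation of $Z$, and satisfies $\Sigma(\gamma Z)=\gamma\Sigma(Z)$ for $\gamma\in\Gamma$.

For a word $w$ in $\cA$, let $\Sigma(w)$ be the support of its set of prefixes in $N_{k-1}$. Because of the shift $t$, it does not depend on $k$.

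\begin{lemma}\label{l:support}
\begin{enumerate}
\item $|\Sigma(Z)|\le s(|Z|)$.
\item If $(w,p)$ is a splitting, then every element of $\Sigma(w)$ has the form $\pm(p_I-c\zeta)$ with $c\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There are at most $8n^3$ active copies. In each of them $X'$ has at most $n$ edges. Every such edge has weight $100\ell\le12n$ for some $\ell$, and has at most $|E_\ell|$ base paths. Now use induction and \eqref{e:s}.

(2) By equivariance we may assume that $p$ is standard. Let $x,y\in\cK$ lie in the same part of the partition. The element $q\mapsto q+(q(x)-q(y))\zeta$ of $M$ fixes $w$, so it preserves the finite set $\Sigma(w)$. This forces $q(x)=q(y)$ for all $q\in\Sigma(w)$. Hence $q=p_I-c\zeta$ for some $I$ and $c$. If $c=0$, then $q=-(p_{I'}-\zeta)$, where $I'$ is the complement of $I$.
\end{proof}

\subsection{The choice of cuts}

Call a connected set, or a word, \emph{unmarked} if its support contains no marked marker. Let $\kappa=(w,p)$ be a splitting of size $\ell$.

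If $w$ is unmarked, put $b_j=0$ for $j<m$. Otherwise, by Lemma \ref{l:support}(2), there is a first $I$ such that $\Sigma(w)$ contains a marked element $\pm(p_I-c\zeta)$ with $c\ne0$. We say that $I$ \emph{carries} $\kappa$. Let $b_j$ be $0$ up to the beginning of $u_I(\kappa)$, increase by $1$ along each edge of $u_I(\kappa)$, and remain equal to $\ell$ afterwards.

Next consider a test $(I,(\kappa_e))$ of size $\ell$, with $\kappa_e=\gamma v_e\kappa$ and $\kappa=(w,p)$. Call $e$ \emph{bad} if $I$ carries $\kappa_e$. Define $\psi\in\Hom(P,\Z)$ by $\psi(q)=(\gamma q)(\xi)$. If $e$ is bad, there is $c\neq0$ such that $\Sigma(w)$ contains one of $\pm(p_I-c\zeta)$ and
\[
\psi(1_{U_e})-c=\psi\big(v_e(p_I-c\zeta)\big)=0 .
\]
There are at most $s(\ell+1)$ possible values of $c$. By Lemma \ref{l:test} and \eqref{e:eps}, at most $|E_\ell|/(\ell(\ell+1))$ indices are bad.

Cut the word $\prod_eu_I(\kappa_e)$ into the single edges of the bad factors and the maximal runs of the other factors. There are at most $m_\ell$ pieces. We take their endpoints, with repetitions if necessary, as the cuts of the test.

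This system of cuts is $\tV$-invariant, and we use it for every $k$.

\begin{lemma}\label{l:cell}
Let $\Lambda$ be a factor coset, and let $B$ be the vertex set of a $2$-cell of $X$. If $\Lambda$ is a coset of $\la r\ra$, then $\beta_\Lambda(B)$ lies in one edge of $\Lambda$. If $\Lambda$ is a coset of $N_{k-1}$, then $\beta_\Lambda(B)$ lies in a translate of an unmarked connected subset of $N_{k-1}$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{l:base}. For the second, recall that connected sets with at most $8$ elements are unmarked. This settles the cells which do not come from grids.

Consider the square $[i,i+1]\times[j,j+1]$ of a grid. By \eqref{e:beta}, its image is contained in the image of one edge of the top side if $i<b_j$. If $i\ge b_j$, it is contained in the image of the piece $[b_j,b_{j+1}]$ of the top side.

For a splitting $(w,p)$, each piece has at most one edge unless $w$ is unmarked. So the assertion holds.

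For a test, a single edge of the top side lies in a square of a splitting grid, which we have just treated. It remains to consider a run of factors $u_I(\kappa_e)$ which are not bad. The map $\beta_\Lambda$ is constant on each of them, except possibly on the one whose base path belongs to $\Lambda$. If the word on this base path is unmarked, the image of the whole run lies in that path, as required. Otherwise $\kappa_e$ is carried by some $I'\ne I$. Then the cuts are constant along $u_I(\kappa_e)$, so the image of the run is a point.
\end{proof}

\subsection{The projection axioms}

A \emph{line} is a left coset in $N$ of a subgroup $\la r\ra\le L(j)$, where $j\in\Z$ and the marker of $r\in\cR$ is marked. We call $j$ its \emph{level}, and we regard the line as a copy of $\R$. Let $\mathbf Y$ be the set of lines.

A line $A\subset N_k$ determines a finite descending chain of \emph{pieces}. It consists of $Y_3$, a copy of $Y_2$, a copy of $Y_1$, a copy $gY$ with its coset $gL$, and then a factor coset $\Lambda\subset gL$. Either $\Lambda=A$, or $\Lambda$ is a coset of $N_{k-1}$ containing $A$ and the chain continues in the same way.

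For $g\in N_k$ define $\pi_A(g)\subset A$ by following this chain. Take the three gates, then the vertices of the image under $\rho$, then their images under $\beta_\Lambda$. If $\Lambda\ne A$, repeat with each element of the resulting finite set. The same procedure defines the projection of a cell of any piece in the chain. Projections of sets are unions of projections.

Since $\rho(\tau_0)=\{1\}$, the set $\pi_A(g)$ does not depend on the choice of $k$. The group $G$ acts on $N=G/(\tV\times\la t\ra)$. This action permutes the lines and preserves the projections.

\begin{lemma}\label{l:short}
Let $A\subset N_k$ be a line. Then $\diam\pi_A(Z)\le1$ for every unmarked connected set $Z\subset N_k$. The same bound holds for every cell of every piece in the chain of $A$.
\end{lemma}

\begin{proof}
We use induction on $k-j$, where $j$ is the level of $A$. Let $gY$ and $\Lambda$ be the first copy of $Y$ and the first factor coset in the chain. By Lemma \ref{l:cell} and the inductive hypothesis, the vertices of a small subgraph of $gX$ project to a set of diameter at most $1$. By Lemma \ref{l:subdiv} this covers the cells of the first four pieces. Later pieces are covered by induction. It also covers $Z$ if $gY$ is not active.

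Suppose that $gY$ is active, and apply Lemma \ref{l:base} to $X'=Z(gY)$. If $\Lambda=A$, then $X'$ has no edge of $A$, because the marker of $A$ is marked. So $\pi_A(Z)$ is a point. Otherwise $\beta_\Lambda$ maps the vertices of $X'$ to a point or into $X'_\Lambda$. The vertex set of $X'_\Lambda$ is connected, and its support is contained in $\Sigma(Z)$. The inductive hypothesis applies.
\end{proof}

For an element $g\in N$ we write $d_A(g,B)=\diam(\pi_A(g)\cup\pi_A(B))$.

\begin{lemma}\label{l:behr}
Let $A\ne B$ be lines. There are sets $A_B\subset A$ and $B_A\subset B$ of diameter at most $1$ such that $\pi_A(B)\subset A_B$, $\pi_B(A)\subset B_A$, and for every $g\in N$
\[
\pi_A(g)\cap A_B\ne\emptyset\quad\text{or}\quad\pi_B(g)\cap B_A\neq\emptyset .
\]
In particular $d_A(g,B)\le2$ or $d_B(g,A)\le2$.
\end{lemma}

\begin{proof}
Consider the last common piece in the chains of $A$ and $B$. It is a tree of spaces, in which the next pieces of the two chains are distinct vertex spaces. If the common piece is a coset of some $L(j)$, we use the Bass--Serre tree of the free product, and the gluing cells are single elements.

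Let $\sigma_A$ and $\sigma_B$ be the gluing cells of these two vertex spaces in the direction of each other. Put $A_B=\pi_A(\sigma_A)$ and $B_A=\pi_B(\sigma_B)$. The diameter bound follows from Lemma \ref{l:short}, and the inclusions from the definition of gates.

Given $g$, choose one of the cells or elements to which it is sent in the common piece, and a vertex space containing it. In a tree, this vertex lies in the direction of the second space as seen from the first, or in the direction of the first as seen from the second. This gives the alternative. The last assertion follows because $\pi_A(g)$ and $\pi_B(g)$ have diameter at most $1$.
\end{proof}

\begin{theorem}\label{t:G}
The projections on $\mathbf Y$ satisfy {\rm (P0)--(P2)} with $\theta=12$. The group $G$ is acylindrically hyperbolic, and $N$ contains a Morse element of $G$.
\end{theorem}

\begin{proof}
Axiom (P0) is contained in Lemma \ref{l:behr}. For (P1), apply that lemma to an element $g\in C$ and use $\diam\pi_A(C),\diam\pi_B(C)\le1$.

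For (P2), choose $k$ with $B,C\subset N_k$. If a line $A$ is not contained in $N_k$, its chain separates from those of $B$ and $C$ at the same place. Then $A_B=A_C$, and $d_A(B,C)\le1$.

Choose $g_0,\dots,g_n\in N_k$ with $g_0\in B$ and $g_n\in C$, such that consecutive elements differ by a letter. Let $A\subset N_k$ satisfy $d_A(B,C)>12$. By Lemma \ref{l:short}, each pair $\{g_i,g_{i+1}\}$ projects to a set of diameter at most $1$. Hence there are three indices $i$ and points of the corresponding sets $\pi_A(g_i)$ at pairwise distance at least $5$.

One triple of indices cannot serve for two lines $A\ne A'$. Indeed, at most one of the three elements would satisfy $d_A(g_i,A')\le2$, and at most one would satisfy $d_{A'}(g_i,A)\le2$. The remaining one would contradict Lemma \ref{l:behr}. This proves (P2).

Finally, $\tV\times\la t\ra$ permutes the pairs $(r,j)\in\cR\times\Z$ freely, and distinct pairs give distinct cyclic subgroups of $N$. So the stabilizer in $G$ of a line $\la r\ra$ is the group $\la r\ra\le N$ itself. Since $G$ contains $\tV$, it is not virtually cyclic. Proposition \ref{p:bbf} completes the proof.
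\end{proof}

Theorem \ref{t:main} follows from Proposition \ref{p:GH} and Theorems \ref{t:H} and \ref{t:G}.

\end{document}
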